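\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{oracle}{Oracle}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calE}{\mathcal E}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Route}{\textsc{Route}}
\newcommand{\Repair}{\textsc{Repair}}

\title{Lazy Expander Hierarchies and\\ Deterministic Near-Linear Time Approximate Max Flow}
\author{Claude}
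\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds a $(1-\eps)$-approximate maximum flow in an undirected graph with arbitrary capacities in $O(m\eps^{-2}\log^{O(1)}(m/\eps))$ time. Randomized algorithms have achieved near-linear time for a decade, while the best deterministic bound for this problem was $m^{1+o(1)}$. Our algorithm also routes general vertex demands and computes fair cuts.

Earlier near-linear time algorithms use randomness to establish that the clusters of a hierarchy are expanders. We never establish this. We treat the clusters as expanders, and correct the hierarchy only when a demand that we actually need cannot be routed. The main work is to show that all such tests and corrections together take near-linear time.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

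Given a capacitated graph and a supply or demand at each vertex, the maximum flow problem asks for a routing that overloads the edges as little as possible. On undirected graphs, Sherman~\cite{She13} and Kelner, Lee, Orecchia, and Sidford~\cite{KLOS14} showed how to approximate the optimum in almost-linear time. Sherman's algorithm is guided by a \emph{congestion-approximator}, a small family of cuts that predicts the congestion of every demand. Peng~\cite{Pen16} combined it with the hierarchical decomposition of~\cite{RST14} to reach $m\log^{O(1)}n$ time. Li, Rao, and Wang~\cite{LRW25} later built a congestion-approximator from the bottom up, and Fleischmann, Li, and Li~\cite{FLL25} sped up that construction using relaxed weak expander decompositions. Vaughn~\cite{Vau26} has since reached $O(m\log^5n\log\log n)$ time for constant accuracy. Most recently, Wice~\cite{Wic26} used these congestion-approximators to solve even the exact directed problem in near-linear expected time.

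All of these near-linear time algorithms are randomized. Each must be convinced that certain clusters have no sparse cut, and each relies for this on a randomized cut player in the cut-matching game~\cite{KRV09}. Deterministic algorithms have not kept up:
\begin{enumerate}
\item Known deterministic expander decompositions~\cite{CGLNPS20,LS21} lose a superpolylogarithmic factor in time or in quality. The best deterministic bound for max flow on capacitated graphs is $m^{1+o(1)}$, whether the answer is approximate~\cite{CGLNPS20} or exact~\cite{BCK+23}. See~\cite{PY26} for a recent account.
\item For global minimum cut, the corresponding gap was closed by decompositions that need to respect only nearly minimum cuts~\cite{KT19,HLRW24}. A flow, however, has to respect cuts of every size.
\end{enumerate}

This paper closes the gap for approximate max flow in undirected graphs.

\begin{theorem}[Informal version of Theorem~\ref{thm:main} and Corollary~\ref{cor:maxflow}]
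There is a deterministic algorithm that, given an undirected graph with arbitrary positive capacities, computes a $(1-\eps)$-approximate max flow and a $(1+\eps)$-approximate minimum $(s,t)$-cut in $O(m\eps^{-2}\log^{O(1)}(m/\eps))$ time. For polynomially bounded integer capacities, the same time suffices to route any demand within a factor $1+\eps$ of its optimal congestion.
\end{theorem}

We also obtain a deterministic near-linear time algorithm for the \emph{fair cuts} of~\cite{LNPS23} (Theorem~\ref{thm:fair}).

We start from two lessons of~\cite{LRW25,FLL25}. The lower levels of a hierarchy can solve the flow problems needed to build the next level, and the clusters need much less than strong expansion. We go further and prove no expansion at all. This takes two new ingredients:
\begin{enumerate}
\item A routing structure for a cluster that may not be an expander. Given $t$ units of demand, it spends $t\log^{O(1)}n$ time and either routes almost all of them or exposes a sparse cut. The cost of repairing all such cuts is near-linear in total.
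\item A flow solver that keeps running while its hierarchy is corrected. Its total work is bounded by the decrease of one convex function. The function is weighted so that this decrease counts operations rather than capacity, which is what allows arbitrary capacities.
\end{enumerate}

The exponent of the logarithm is large, and we have made no attempt to reduce it. The final hierarchy is only known to be good for the demands that arose during the run. In particular, we do not obtain a deterministic near-linear time expander decomposition or congestion-approximator, and we do not derandomize the exact algorithm of~\cite{Wic26}.

\section{Technical Overview}

\paragraph{Trusting the hierarchy.}
We keep nested partitions $\calP_0,\calP_1,\ldots$ for geometrically decreasing scales $\rho_0,\rho_1,\ldots$, and a vertex measure $\mu$ of total size $O(m)$. We act as if each cluster of $\calP_j$ could route every balanced demand of size $\rho_j\mu$. At first this is plainly false, since the clusters are just components of the edges heavier than $\rho_j$.

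The plan is to find a flow that leaves very little excess on every cluster, and then to try routing the excess. If this succeeds, it does not matter whether the clusters expand. If it fails, the stuck excess points to a sparse cut, so the demand does the job of the cut player.

The difficulty is that failures can arrive one at a time. Picture a long chain of small pockets hidden in one cluster. Once the first pocket is found, the corrected flow pushes its excess into the second, and so on. We cannot afford a pass over the graph for each pocket. Both the flow and the test of its excess must therefore be updated at a cost proportional to what changed.

\paragraph{Updating the flow.}
We represent the flow by vertex potentials, and raise or lower a whole cluster whenever its excess is too large. Cuts have been used as coordinates for potentials before, in Laplacian solving~\cite{HJPW23} and in~\cite{Wic26}. We make the flow on an edge respond to the potentials at a rate set by the highest level at which the edge is cut. A step on a cluster $X$ then takes about $\mu(X)$ time and decreases the objective by about $\mu(X)$, whatever the capacities are. Refining the hierarchy never increases the objective, so the solver never restarts.

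\paragraph{Testing the excess.}
We write the excess as a sum of one demand per level, each made of equal-sized \emph{charges}, so that only near-linearly many charges ever change. The charges are paired along \emph{shortcuts}, which are virtual edges that we have already embedded in the graph. Each cluster stores its shortcuts in a \emph{tower} of smaller and smaller graphs, in the manner of a superconcentrator~\cite{Pip77}. A batch of $t$ charges climbs the tower by local flow computations until it reaches a graph of size about $t$. The logarithmic method~\cite{BS80} turns this batch routine into a dynamic one.

A failed local flow gives a sparse cut in one graph of the tower. We add a matching across the cut, using up edges of the graph below. An entropy potential, in the spirit of~\cite{KKOV07}, bounds the total size of these matchings. At the bottom of the tower, we call the solver recursively on the lower levels of the hierarchy, as in~\cite{LRW25,FLL25}. That call is local. It supplies new shortcuts or finds a true sparse cut, which splits the cluster.

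\paragraph{Keeping the congestion polylogarithmic.}
New shortcuts are built from old ones, so congestion could multiply from level to level. Three rules prevent this. Inside a tower, an edge is used in at most one higher edge. Between levels, a recursive call uses the real edges for its main flow and only a tiny fraction of each old shortcut. Finally, whenever a recursive call sends flow onward from a vertex, we increase the measure of that vertex by a small factor, so that it absorbs more flow next time. The total measure stays $O(m)$, so each vertex forwards flow only polylogarithmically many times. This last rule resembles congestion balancing~\cite{BPS20}.

\section{Organization of the Paper}
Section~\ref{sec:hierarchy} defines the hierarchy. Section~\ref{sec:tower} develops the towers, assuming a matching player (Oracle~\ref{ora:matching}). Section~\ref{sec:solve} gives the flow solver, and Section~\ref{sec:player} uses it to implement the matching player and to bound the congestion of all shortcuts. Section~\ref{sec:main} proves the main theorem. Appendix~\ref{sec:fair} treats fair cuts, and Appendix~\ref{sec:omitted} contains a standard local flow argument and some implementation details.

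\section{Preliminaries}

\paragraph{Graphs and flows.}
The input is an undirected loopless graph $G=(V,E,\bc)$ with $n$ vertices, $m$ edges, and integer capacities $c_e\in[1,W]$. Until Section~\ref{sec:main} it is connected. We write $\delta S$ for the capacity of the edges leaving $S$, and $\bx(S)=\sum_{v\in S}\bx(v)$. A \emph{demand} is a vector $\bb$ with $\bb(V)=0$. A flow \emph{routes} $\bb$ if its net outflow at each $v$ is $\bb(v)$, and its \emph{congestion} is $\max_e|f_e|/c_e$. For an unweighted multigraph $H$, we write $|H|$ for its number of nodes and $\delta_H(S)$ for the number of edges between $S$ and its complement $\overline S$. Logarithms are base $2$.

\paragraph{Parameters.}
Let $0<\eps\le1$, and let $L=\Theta(\log(2mW/\eps))$ with a sufficiently large implied constant. We may assume that $\eps$, $W$, and $L$ are powers of two. The notation $\Ot$ hides fixed powers of $L$. Set
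\[
\eta=L^{-2},\quad D=L^5,\quad \kappa=L^7,\quad h=L^8,\quad K=L^{13},\quad k=L^{33},\quad \theta=\eps/k^3 .
\]
Demands have dyadic entries with $O(L)$ bits. All numbers in the algorithm then have $O(L)$ bits.

\paragraph{Tools.}
We use the following deterministic algorithms.

\begin{fact}[\cite{HLT01}]\label{fact:conn}
The connected components of a graph can be maintained under edge deletions in $O(m\log^2n)$ total time. The size of a component can be reported in $O(\log n)$ time, and its vertices in $O(\log n)$ time each.
\end{fact}

\begin{fact}[\cite{ST83,KP15}]\label{fact:round}
A flow with $m'$ arcs can be made acyclic, by canceling flow around cycles, in $O(m'\log m')$ time. In the same time, a flow from a single source to a single sink can be made integral without decreasing its value, by rounding the flow on each arc up or down.
\end{fact}

\section{The Lazy Hierarchy}\label{sec:hierarchy}

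The objects in this section, and the towers in the next, are shared by all recursive calls.

\paragraph{Levels.}
Let $\rho_j=W/k^j$, and let $J$ be the smallest index with $\rho_J<1/m$. Then $J<L/2$. Each edge has a \emph{level} $\ell(e)\le J$. It starts as the largest $j$ with $c_e\le\rho_j$, and it can only increase. Let $F_j=\{e:\ell(e)\ge j\}$, and let $\calP_j$ be the partition of $V$ into the components of $(V,E\setminus F_j)$, called \emph{clusters}. Thus $\calP_0$ consists of singletons, $\calP_{J+1}=\{V\}$, and each partition refines the next. Note that
\begin{equation}\label{eq:heavy}
c_e>\rho_j\qquad\text{for all }e\notin F_j .
\end{equation}

\paragraph{Measure.}
The \emph{weight} of an edge is $\omega_e=c_e/\rho_{\ell(e)}$, which starts at most $1$. Each vertex has a nondecreasing counter $\tilde\mu(v)$, initially its number of incident edges, and its \emph{measure} is $\mu(v)=\lfloor\tilde\mu(v)\rfloor$. To \emph{promote} an edge $e$, we raise its level and then add $\lceil\omega_e\rceil$ to the counters of both endpoints. So at all times
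\begin{equation}\label{eq:weights}
\sum_{e\ni v}\lceil\omega_e\rceil\le\mu(v)\quad\text{for all }v,\qquad\text{and hence}\qquad \bc(F_j)\le\rho_j\mu(V).
\end{equation}
Until Lemma~\ref{lem:measure}, we analyze an initial part of the run during which $\tilde\mu(V)\le5m$. That lemma shows that the whole run has this property.

\paragraph{Moves.}
Edges are promoted one at a time, and we maintain the partitions by Fact~\ref{fact:conn}. When a cluster splits, a side with at least half of the vertices keeps the identity of the cluster. The vertices of the other side \emph{move} to a new cluster. A vertex moves at most $\log n$ times per level. The \emph{churn} of a time interval is the increase of $\mu(V)$ during it, plus the final value of $\mu(v)$ for each move of a vertex $v$ during it. The total churn is $\Ot(m)$.

\paragraph{Shortcuts.}
A \emph{shortcut of class $j$} is a virtual edge between two vertices, together with a walk between them made of edges of $G$ and older shortcuts. Repeated substitution \emph{unrolls} it into a walk in $G$. The \emph{congestion} of a set of shortcuts is the congestion in $G$, without cancellation, of sending $\rho_j$ along each of its shortcuts of class $j$. We never forget a shortcut, even after it leaves our data structures. Lemma~\ref{lem:congestion} will bound the congestion of all shortcuts ever created.

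\section{Routing in a Cluster That May Not Expand}\label{sec:tower}

For $1\le j\le J$, every cluster of $\calP_j$ has a \emph{tower} of class-$j$ shortcuts. Fix such a cluster $C$.

\subsection{Towers}

When $C$ is created, we take a spanning tree of it that avoids $F_j$ and list its vertices in depth-first order. This list is the \emph{line}. Consecutive vertices of the line are joined by tree paths, and each tree edge lies on at most two of these paths. The line stays fixed when vertices later leave $C$.

The tower is a rooted tree of \emph{nodes}. Each node has a nonnegative \emph{height}, one less than that of its parent. For each $i$ there is also a multigraph $H_i$ on the nodes of height $i$. We maintain the following.
\begin{itemize}
\item Each node has a \emph{range}, which is a dyadic interval of positions on the line contained in the range of its parent. The first vertex of the range is the \emph{location} of the node.
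\item Each node is \emph{live} or \emph{dead}. The live nodes of height $0$ are called \emph{tokens}. There are exactly $\mu(v)$ tokens with range $\{v\}$ for each $v\in C$, and no others. A node of positive height is live exactly when it has children, and these form its \emph{family}.
\item When a node dies, its range shrinks to its location. It keeps its parent and its edges until it is explicitly removed. It never receives another edge or child.
\item Each edge of $H_i$, and each \emph{link} from a child to its parent, is a class-$j$ shortcut between the locations of its ends. The walk of a link follows the line.
\end{itemize}

A new tower has no edges. It consists of the tokens and a root of height $1$ whose range covers the line. When $\mu(v)$ grows, the new tokens become siblings of an existing token at $v$. When $v$ leaves $C$, its tokens die.

A live node is \emph{worn} if it has received $D$ edges during its life, and \emph{crowded} if it has received more than $K$ children during its life. After every change, we split worn and crowded nodes until none remain. To \emph{split} a node $a$:
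\begin{enumerate}
\item If $a$ is the root, create a new root above it with the same range.
\item If $a$ is a token, create one new token at its vertex. If $a$ has positive height and its range is a single vertex, divide its children evenly between two new nodes with that range. Otherwise, first split the child of $a$ that has the same range as $a$, if there is one. Then hand the children of $a$ to two new nodes whose ranges are the halves of its range.
\item Discard a new node of positive height if it has no children. Make the new nodes siblings of $a$, and let $a$ die.
\end{enumerate}
All nodes of a given positive height arise from one root by splitting. So a range with more than one position belongs to at most one node of each height, over the entire run. In particular, step 2 has at most one child to split, and afterwards every child lies in one half.

We record a link as a shortcut only if it is present once the splitting has stopped. At those times, families have at most $K$ nodes. Edges will always be added in matchings, so degrees are at most $D$.

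\begin{claim}\label{cl:links}
The links of all towers together have congestion at most $2L^{17}$.
\end{claim}
\begin{proof}
A link passes between two consecutive vertices of the line only if both lie in the range of the parent. At most $L$ nodes of each height ever have such a range, each has at most $K$ recorded links to children, and there are at most $L$ heights (Lemma~\ref{lem:tower} below). So one tower uses a tree edge at most $2KL^2$ times. An edge lies in the trees of at most $J(1+\log n)\le L^2$ towers, and by~\eqref{eq:heavy} its capacity exceeds $\rho_j$ whenever the tower has class $j$.
\end{proof}

\subsection{Repairing a Sparse Cut}

Let $\psi_i=(L-5i)\eta$. Heights will never exceed $L/10$, so $1/(2L)\le\psi_i\le1/L$. A \emph{sparse cut at height $i$} is a set $S$ of nodes of $H_i$ with $1\le|S|\le|\overline S|$ and $\delta_{H_i}(S)\le\psi_i|S|$.

We find paths and sparse cuts by a local version of Dinic's algorithm, as in~\cite{OZ14}. The proof is in Appendix~\ref{sec:omitted}.

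\begin{lemma}[Local flow]\label{lem:local}
Let $H$ have maximum degree at most $D$ and $\log|H|\le L/10$, and give each edge an integer capacity $\sigma\ge1$. Suppose we have disjoint \emph{source groups} and disjoint \emph{sink groups}. Each group is a nonempty set of at most $K$ nodes with a positive integer budget, and a source group may meet a sink group. The source groups are listed, and each node points to its sink group. Let $t$ be the total source budget and $n_0$ the number of nodes in no sink group.

In $\Ot(t+n_0)$ time, we find some number $p$ of paths from source groups to sink groups that respect all budgets and capacities and have total length at most $ph$. Let $A^+$ and $A^-$ be the unions of the source groups and of the sink groups with unspent budget. If both are nonempty, we also find a set $U$ with
\[
A^+\subseteq U,\qquad A^-\subseteq\overline U,\qquad \delta_H(U)\le p/\sigma+\eta\min(|U|,|\overline U|).
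\]
\end{lemma}

New edges for $H_0$ come from the following oracle, which we implement in Section~\ref{sec:player}.

\begin{oracle}[Matching Player]\label{ora:matching}
A \emph{request} is a nonempty set $Q$ of tokens of a tower that has at least $0.9|Q|$ other tokens. The oracle returns either nothing, or a matching of at least $|Q|/10$ class-$j$ shortcuts between $Q$ and the other tokens. During the call, this tower changes only through the arrival of new tokens, except that a call returning nothing may also split $C$.
\end{oracle}

\begin{center}
\fbox{\parbox{0.95\textwidth}{
$\Repair(i,S)$, for a sparse cut $S$ at height $i$ of size $t=|S|$:
\begin{enumerate}
\item \emph{Cleanup.} If one of $S,\overline S$ has fewer than $(1-1/L)t$ live nodes, remove all dead nodes of that side, with their edges, and stop.
\item \emph{Request.} If $i=0$, call Oracle~\ref{ora:matching} on the tokens in $S$. Add the matching to $H_0$ if one is returned, and stop.
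\item Apply Lemma~\ref{lem:local} to $H_{i-1}$ with $\sigma=1$. The source groups are the families of the live nodes of $S$, the sink groups are the families of the live nodes of $\overline S$, and all budgets are $1$.
\item \emph{Transfer.} If $p>(\psi_i+\eta)t$, delete the edges of the $p$ paths from $H_{i-1}$. For each path, join the parents of its ends by a new edge of $H_i$, whose walk is the path with a link at either end. Stop.
\item Otherwise, call $\Repair(i-1,S')$, where $S'$ is the smaller of $U$ and $\overline U$.
\end{enumerate}}}
\end{center}

A repair ends in exactly one cleanup, request, or transfer. We call this its \emph{event}, and the \emph{size} of the event is the value of $t$ in the last call.

\begin{claim}\label{cl:descent}
The set $S'$ in step 5 is a sparse cut at height $i-1$. The event of $\Repair(i,S)$ has size $t^*\ge|S|/2$. The repair takes $\Ot(t^*)$ time, apart from the oracle and from removing and splitting nodes.
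\end{claim}
\begin{proof}
In step 5 we have $p\le(\psi_i+\eta)t\le t/L$. So at least $(1-2/L)t$ groups on each side have unspent budget, and $t'=|S'|\ge(1-2/L)t$. Therefore
\[
\delta_{H_{i-1}}(S')\le(\psi_i+\eta)(1+3/L)t'+\eta t'\le(\psi_i+5\eta)t'=\psi_{i-1}t' .
\]
Since $(1-2/L)^{L/10}\ge1/2$, every call in the recursion has $t\le2t^*$. Each takes $\Ot(t)$ time, because $n_0\le Kt$ in step 3.
\end{proof}

\paragraph{Convergence analysis.}
For a multigraph $H$, define
\[
\Phi(H)=\min_{\mathcal X}\Big(\delta_H(\mathcal X)+\sum_{X\in\mathcal X}|X|\log|X|\Big),
\]
where $\mathcal X$ ranges over partitions of the nodes and $\delta_H(\mathcal X)$ counts the edges between parts. Clearly $0\le\Phi(H)\le|H|\log|H|$. Adding nodes or edges never decreases $\Phi$, and deleting an edge decreases it by at most $1$.

\begin{claim}\label{cl:potential}
Adding a matching of $p$ edges between $S$ and $\overline S$ increases $\Phi(H)$ by at least $p-\delta_H(S)$. Removing any subset of a node set $X$ decreases $\Phi(H)$ by at most $\delta_H(X)+|X|\log|X|$.
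\end{claim}
\begin{proof}
Let $\mathcal X$ be optimal for the new graph $H'$, and suppose that $q$ of the new edges lie inside its parts. Split every part along $S$. Splitting $X$ decreases the second term of the objective by at least $\min(|X\cap S|,|X\setminus S|)$, and these amounts sum to at least $q$. Evaluating the refined partition in $H$ gives
\[
\Phi(H)\le\Phi(H')-(p-q)+\delta_H(S)-q .
\]
For the second statement, add the part $X$ to an optimal partition of $H-X$, and use monotonicity.
\end{proof}

\begin{lemma}\label{lem:tower}
Let $N\le\mu(V)$ be the number of tokens given to a tower so far, not counting those created by splitting. Then:
\begin{enumerate}
\item The tower has had at most $2N+1$ nodes, and its height is at most $L/10$.
\item The events that added a matching have total size at most $8L^4N$.
\item The cleanups have total size at most $2LN$.
\item Removing and splitting nodes has taken $\Ot(N)$ time.
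\end{enumerate}
\end{lemma}
\begin{proof}
For each height $i$ below the current root, let $B_i$ be the number of nodes ever created, $R_i$ the number of splits begun, and $T_i$ the total size of the events that added a matching to $H_i$. At most $T_i$ edges were ever added to $H_i$. Put $\beta=L^{11}$ and
\[
B=\sum_i\beta^iB_i,\qquad R=\sum_i\beta^iR_i,\qquad T=\sum_i\beta^iT_i .
\]
We show that $B\le2N$, which gives (1). We use induction over time. A split creates at most three nodes, so we may assume that $\log B_i\le L/10$ and that the height is at most $L/10$.

\emph{Matchings.} A matching added in an event of size $t$ has more than $(\psi_i+\eta)t$ edges. For a request this holds because $|Q|/10\ge0.09t$. By Claim~\ref{cl:potential}, the matching increases $\Phi(H_i)$ by at least $\eta t$. A cleanup on side $X$ removes more than $|X|/L\ge t/L$ nodes and decreases $\Phi(H_i)$ by at most $L|X|$. So cleanups decrease $\Phi(H_i)$ by at most $L^2B_i$ in total. Transfers to height $i+1$ decrease it by at most $hT_{i+1}$. As $\Phi(H_i)\le LB_i$,
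\[
\eta T_i\le2L^2B_i+hT_{i+1},\qquad\text{that is,}\qquad T_i\le2L^4B_i+L^{10}T_{i+1}.
\]
Summing with weights $\beta^i$ gives $T\le4L^4B$.

\emph{Splits.} At most $2T_i/D$ nodes of height $i$ become worn. At most $R_{i+1}$ splits at height $i$ are forced by the split of a parent. It remains to count crowded nodes.

A node of height $i-1$ has at most $L$ parents in its life whose range is not a single vertex, since each such parent has half the range of the one before. So at most $LB_{i-1}/K$ of these parents become crowded. For the live nodes of height $i$ whose range is a single vertex, consider the sum of $\max(x-K/2,0)$, where $x$ is the number of children the node has received. Splitting such a node does not increase the sum, and decreases it by at least $K/2$ if the node is crowded. Apart from these splits, each node of height $i-1$ increases the sum at most once, by $1$. So at most $2B_{i-1}/K$ of these nodes are split for being crowded. Altogether, with $B_{-1}=0$,
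\[
R_i\le\frac{2T_i}{D}+\frac{2LB_{i-1}}{K}+R_{i+1}.
\]
Summing with weights $\beta^i$ gives $R\le8B/L+2B/L+R/\beta$, so $R\le B/6$.

\emph{Nodes.} We have $B_0\le N+R_0$. A positive height below the root has seen at least one split, so there $B_i\le1+2R_i\le3R_i$. Hence $B\le N+3R\le N+B/2$. This proves $B\le2N$, and (2) and (3) follow from the bounds above.

For (4), the only cost not yet bounded is that of relinking children. Halving ranges relinks each node at most $L$ times. Dividing families evenly costs $O(L)$ amortized time per node, by the potential $\sum x\log x$ over the sizes $x$ of these families.
\end{proof}

\subsection{Routing Charges}

Set $Z=8k$ and $\sigma_0=ZL^5$.

\begin{lemma}\label{lem:route}
Suppose $t\ge1$ positive and $t$ negative \emph{charges} are placed on the vertices of $C$, with at most $Z\mu(v)$ of each sign at $v$. There is a procedure \Route{} that runs in $\Ot(t)$ time, does not change the tower, and returns one of the following:
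\begin{enumerate}
\item A sparse cut, at some height, of size at least $t/(ZL^3)$.
\item A pairing of all but at most $t/L^2$ positive charges with distinct negative charges. Each pair is joined by a walk of shortcuts of this tower, and no shortcut is used more than $2\sigma_0$ times.
\end{enumerate}
\end{lemma}
\begin{proof}
Assign the charges to tokens at their vertices, with at most $Z$ of each sign per token. We process heights $i=0,1,\ldots$ in turn. On reaching height $i$, each surviving charge sits at a node of $H_i$, with at most $Z$ of each sign per node. All calls to Lemma~\ref{lem:local} use $H_i$ and $\sigma=\sigma_0$.

Suppose first that there are at least $2t$ live nodes of height $i+1$. We treat the two signs separately. Each node holding charges of the given sign is a source group, whose budget is its number of such charges. Each family in $H_i$ is a sink group with budget $Z$, so $n_0=0$. At least $t$ families keep unspent budget. If at least $t/L^3$ charges get no path, then both sides of $U$ have at least $t/(ZL^3)$ nodes, and so
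\[
\delta_{H_i}(U)\le t/\sigma_0+\eta\min(|U|,|\overline U|)\le2\eta\min(|U|,|\overline U|).
\]
The smaller side is a sparse cut, and we return it. Otherwise we drop the charges without a path. Every other charge follows its path and then the link to height $i+1$.

Now suppose that there are fewer than $2t$ live nodes of height $i+1$. This happens at the latest just below the root. Then $|H_i|<2Kt$. Apply Lemma~\ref{lem:local} with the nodes holding positive charges as source groups and those holding negative charges as sink groups, with their numbers of charges as budgets. If at least $t/L^3$ charges of each sign get no path, we obtain a sparse cut exactly as before. Otherwise we return the pairs given by the paths.

Fewer than $t/L^3$ charges of each sign are dropped per height, and the last step loses fewer than $t/L^3$ further pairs. Each edge is used at most $\sigma_0$ times per sign, and each link at most $Z$ times per sign.
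\end{proof}

\section{Solving Flow Problems While the Hierarchy Changes}\label{sec:solve}

Let $\varphi(\xi)=\xi^2/2$ for $|\xi|\le1$ and $\varphi(\xi)=|\xi|-1/2$ otherwise, and let $\chi(\xi)=\varphi(\max(\xi,0))$. A \emph{problem of level $j$} concerns a cluster $C\in\calP_j$ and the set $E_C$ of edges inside $C$ of level less than $j$. Its \emph{energy}, a function of potentials $\bx\in\mathbb R^C$, is
\[
\calE(\bx)=\kappa'\sum_{e=vw\in E_C}\omega_e\,\varphi\big(\rho_{\ell(e)}(x_v-x_w)\big)+\sum_{v\in C}g_v(x_v).
\]
Here $\ell(e)$ and $\omega_e$ always denote current values, while the functions $g_v$ are fixed at the start. We need two kinds of problem.
\begin{itemize}
\item The \emph{main problem}, for a demand $\bb$, has $j=J+1$, $C=V$, $\kappa'=1$, and $g_v(\xi)=-\bb(v)\xi$.
\item The problem for a \emph{request} $Q$ in the class-$j$ tower of $C$ has $\kappa'=\kappa$ and
\[
g_v(\xi)=a(v)\,\chi(\kappa-\rho_j\xi)+d(v)\,\chi(\rho_j\xi).
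\]
Here $a(v)$ and $d(v)$ count the tokens at $v$ inside and outside $Q$ when the request is made.
\end{itemize}
In both cases $g_v$ is convex and $g_v'$ is $\rho_j^2\mu(v)$-Lipschitz.

Solving a problem of level $j$ will trigger only requests of lower levels, and a request of level $i$ promotes edges only to level $i$. So $C$ and $E_C$ stay fixed while the problem is being solved, although the partitions below level $j$ and the measure may change. At most one problem of each level is open at any time.

\subsection{Descent on Clusters}

Let $\tau_i=\theta\rho_i$. The potentials define a flow on each edge $e=vw\in E_C$, namely $\kappa'c_e\varphi'(\rho_{\ell(e)}(x_v-x_w))$ from $v$ to $w$, rounded toward zero to a multiple of $\tau_{\ell(e)}$. The \emph{excess} $\ex(v)$ is $-g_v'(x_v)$ minus the net outflow at $v$. Without the rounding, $\ex$ would be the negative gradient of $\calE$.

For $0\le i<j$, a cluster $X\in\calP_i$ inside $C$ is \emph{violated} if $|\ex(X)|>2\tau_i\mu(X)$. A \emph{step} on $X$ changes every potential in $X$ by $\theta/(2\kappa\rho_i)$, in the direction of the sign of $\ex(X)$. The \emph{volume} of the step is $\mu(X)$.

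\begin{claim}\label{cl:step}
A step on a violated cluster $X$ decreases $\calE$ by at least $\theta^2\mu(X)/(4\kappa)$. It changes the flow on an edge $e$ leaving $X$ by at most $(\omega_e+2)\tau_{\ell(e)}$, and it changes $g_v'(x_v)$ by at most $\tau_j\mu(v)$. Promoting an edge never increases $\calE$.
\end{claim}
\begin{proof}
Every edge leaving $X$ has level at least $i$, and there are at most $\mu(X)$ of them by~\eqref{eq:weights}. So rounding affects $\ex(X)$ by at most $\tau_i\mu(X)$, and the derivative of $\calE$ in the direction of the step is at most $-\tau_i\mu(X)$. Again by~\eqref{eq:weights}, this derivative has Lipschitz constant at most
\[
\kappa\sum_{e\text{ leaving }X}\omega_e\rho_{\ell(e)}^2+\rho_j^2\mu(X)\le2\kappa\rho_i^2\mu(X).
\]
The decrease is therefore at least $\mu(X)\big(\theta^2/(2\kappa)-\theta^2/(4\kappa)\big)$. The unrounded flow on $e$ changes by at most $\kappa\omega_e\rho_{\ell(e)}^2\cdot\theta/(2\kappa\rho_i)\le\omega_e\tau_{\ell(e)}$, and the bound for $g_v'$ is the same calculation. Finally, $\varphi(\rho\xi)/\rho$ is nondecreasing in $\rho>0$, because $\varphi$ is convex and $\varphi(0)=0$. A promotion decreases $\rho_{\ell(e)}$.
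\end{proof}

\subsection{Decomposing the Excess into Charges}

Suppose no cluster is violated. Put $\bz_0=\ex$. For $1\le i<j$, let $\br_i(v)\in[0,\tau_i)$ be the remainder of $\ex(v)$ modulo $\tau_i$. We maintain a vector $\by_i$, initially zero, whose entries are multiples of $\tau_i$ and which satisfies
\[
|\by_i|\le3\tau_i\mu,\qquad \by_i(X)=(\ex-\br_i)(X)\quad\text{for all }X\in\calP_i\text{ inside }C.
\]
The target $(\ex-\br_i)(X)$ is a multiple of $\tau_i$ of absolute value at most $3\tau_i\mu(X)$. So we can always restore the equality by changing entries of $\by_i$ in the needed direction, one unit $\tau_i$ at a time, at vertices that have room. Define
\[
\bz_i=\br_i+\by_i,\qquad \bq_i=\bz_{i-1}-\bz_i .
\]
For every $i<j$ we have $|\bz_i|\le4\tau_i\mu$. Moreover, $\bz_i$ is congruent to $\ex$ modulo $\tau_i$ and has the same sums as $\ex$ on the clusters of $\calP_i$. It follows that
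\begin{equation}\label{eq:decomp}
\ex=\bq_1+\cdots+\bq_{j-1}+\bz_{j-1},
\end{equation}
where $\bq_i/\tau_i$ is an integer vector, is at most $Z\mu$ in absolute value, and sums to zero on each cluster of $\calP_i$. We view $\bq_i(v)/\tau_i$ as a signed number of \emph{charges of class $i$} at $v$.

Some positive charges are paired with negative charges of the same class and cluster, by walks that \Route{} found earlier. For each class and cluster, the pairs are stored in \emph{slots} $0,1,2,\ldots$, and all pairs in one slot come from a single call to \Route. A pair is dissolved when one of its charges disappears or when one of its vertices moves to a new cluster of that level. Thus each cluster has equally many unpaired charges of the two signs. Charges and slots are private to one call of \Solve.

\begin{center}
\fbox{\parbox{0.95\textwidth}{
$\Solve$: start with $\bx=0$ and repeat the following.
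\begin{enumerate}
\item While some cluster is violated, take a step on it.
\item Update the vectors $\bz_i$, the charges, and the pairs. If all charges are paired, return.
\item Choose a class and a cluster with unpaired charges. Let $t_\lambda$ count its positive charges that are unpaired or lie in slots $0,\ldots,\lambda$. Take the least $\lambda\ge0$ with $t_\lambda\le2^\lambda$. Call \Route{} on the unpaired charges and the charges in slots $0,\ldots,\lambda$.
\item If \Route{} returns a pairing, empty these slots and store the pairing in slot $\lambda$. The charges it omits are now unpaired. If \Route{} returns a sparse cut, leave the slots alone and call \Repair{} on the cut.
\end{enumerate}}}
\end{center}

There are at most $Z\mu(V)$ charges of one class, so at most $L$ slots are ever used.

\begin{lemma}\label{lem:output}
When \Solve{} returns, it has potentials $\bx$ and a flow on $E_C$ and on shortcuts of classes less than $j$ such that:
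\begin{enumerate}
\item Each $e\in E_C$ carries at most $\kappa'c_e$, and each shortcut of class $i$ carries at most $\eps\rho_i/k$.
\item The net outflow is zero outside $C$. At $v\in C$ it is $-g_v'(x_v)-\bz(v)$, where $|\bz|\le4\tau_{j-1}\mu\le\rho_j\mu/100$.
\end{enumerate}
At any time, if the steps so far have total volume $M$, then $\calE(\bx)\le\sum_vg_v(0)-\theta^2M/(4\kappa)$.
\end{lemma}
\begin{proof}
Take the flow defined by $\bx$. For each pair of class $i$, add $\tau_i$ along its walk from the positive charge to the negative one. By~\eqref{eq:decomp}, property (2) holds with $\bz=\bz_{j-1}$. A shortcut belongs to a single tower, so it is used by at most $L$ slots. It therefore carries at most $2L\sigma_0\tau_i=16L^6k\theta\rho_i\le\eps\rho_i/k$. The energy bound is Claim~\ref{cl:step}.
\end{proof}

\subsection{Running Time}

\begin{lemma}\label{lem:time}
Consider a call to \Solve{} whose steps have total volume $M$ and during which the churn is $\Lambda$. Let $M_0=m$ for the main problem and $M_0=|Q|$ for a request. Apart from the iterations' calls to \Route{} that return a cut and the repairs that follow them, the call takes $\Ot(M+(M_0+\Lambda)/\theta)$ time, plus $\Ot(1)$ time per repair.
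\end{lemma}
\begin{proof}
A step on $X$ takes $\Ot(\mu(X))$ time; Appendix~\ref{sec:omitted} describes the bookkeeping. Consider two consecutive executions of line 2. Between them, the hierarchy first changes, with some churn $\Lambda'$, and then we take steps of some total volume $M'$. Let $\Xi=M'+\kappa\Lambda'/\theta$. We claim that each $\bz_i$ changes in $O(\Xi)$ entries and by $O(\tau_i\Xi)$ in $\ell_1$-norm.

An edge that is now outside $F_i$ has changed its flow by a multiple of $\tau_i$, and both of its ends lie in one cluster of $\calP_i$. It affects neither $\br_i$ nor the sum of $\ex$ over any old or new cluster of $\calP_i$. Let $\boldsymbol\alpha$ be the rest of the change in $\ex$, which comes from edges of $F_i$ and from the terms $g_v'$. A promotion changes the flow on $e\in F_i$ by at most $2\kappa c_e\le2\kappa\omega_e\tau_i/\theta$, where $\omega_e$ is the new weight, and it adds at least $\lceil\omega_e\rceil$ to the churn. By Claim~\ref{cl:step} and~\eqref{eq:weights}, a step on $X$ contributes $O(\tau_i\mu(X))$ to $\|\boldsymbol\alpha\|_1$. So $\boldsymbol\alpha$ has $O(\Xi)$ nonzero entries and norm $O(\tau_i\Xi)$. Since $F_0=E$, this proves the claim for $i=0$.

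For $i\ge1$, the vector $\br_i$ changes only on the support of $\boldsymbol\alpha$. Hence the gaps $|(\ex-\br_i-\by_i)(X)|$, summed over the \emph{old} clusters $X$, total $O(\tau_i\Xi)$. Each old cluster now consists of one cluster that kept its identity and some clusters $X'$ all of whose vertices have moved. The gap of such an $X'$ is at most $6\tau_i\mu(X')$, because $X'$ is not violated. By the triangle inequality, the gaps of the \emph{new} clusters also total $O(\tau_i\Xi)$. This bounds the change in $\by_i$ and proves the claim.

Consequently $\Ot(\Xi)$ charges appear, disappear, or lose their partner, and line 2 takes $\Ot(\Xi)$ time. For the first execution of line 2 in a request, we include the initial excess in $\boldsymbol\alpha$. It has at most $|Q|$ nonzero entries and norm $\rho_j|Q|\le\tau_i|Q|/\theta$. In the main problem, the first execution takes $\Ot(m)$ time, because $|\bz_i|\le4\tau_i\mu$.

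It remains to pay for the calls to \Route{} that return a pairing. Let the \emph{rank} of a positive charge be its slot number, or $-1$ if it is unpaired. In a call with $t=t_\lambda$, more than $t/2$ of the positive charges have rank below $\lambda$. For $\lambda\ge1$ this holds because $t_{\lambda-1}>2^{\lambda-1}$, and for $\lambda=0$ the only positive charge is unpaired. At most $t/L^2$ charges are left unpaired, and each loses at most $L$ in rank. So the total rank rises by at least $t/3$. The sum of $L-\text{rank}$ over all positive charges is nonnegative, and otherwise grows by at most $L+1$ for each charge that appears or loses its partner in line 2. This pays for the $\Ot(t)$ time of each such call.
\end{proof}

\section{Implementing the Matching Player}\label{sec:player}

\subsection{Answering One Request}

Let $Q$ be a request in the class-$j$ tower of $C$, and write $\rho=\rho_j$. We run \Solve{} on its problem. The energy is nonnegative and starts at most $\kappa|Q|$. By Lemma~\ref{lem:output},
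\begin{equation}\label{eq:request}
\calE(\bx)\le\kappa|Q|\qquad\text{and}\qquad M\le4\kappa^2|Q|/\theta^2 .
\end{equation}
When \Solve{} returns, write $-g_v'(x_v)=\Delta(v)-\gamma(v)$, where
\[
\Delta(v)=\rho\,a(v)\,\chi'(\kappa-\rho x_v)\in[0,\rho a(v)],\qquad \gamma(v)=\rho\,d(v)\,\chi'(\rho x_v)\in[0,\rho d(v)].
\]
If $\mu(C)$ grew by more than $|Q|$ during the call, we declare the request \emph{stale} and return nothing. Otherwise there are two cases.

\paragraph{Case 1: $\Delta(C)<\rho|Q|/4$.}
Here we split the cluster.

\begin{claim}\label{cl:cut}
Some set $Y=\{v\in C:\rho x_v>\xi\}$ with $\xi\in[\kappa/4,\kappa/2]$ has $\mu(Y)\ge|Q|/2$ and $\mu(C\setminus Y)\ge|Q|/2$, and the edges of $E_C$ leaving it have capacity at most $18\rho|Q|/\kappa$.
\end{claim}
\begin{proof}
Let $U=\{v\in C:\rho x_v>\kappa/4\}$. By~\eqref{eq:request}, we have $d(U)(\kappa/4-1/2)\le\kappa|Q|$, so $d(U)\le5|Q|$. The request is not stale, so $\mu(U)\le7|Q|$. Using $|\xi|\le\varphi(\xi)+1/2$ together with~\eqref{eq:request} and~\eqref{eq:weights}, the edges of $E_C$ that meet $U$ satisfy
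\[
\sum_{e=vw}c_e|x_v-x_w|\le|Q|+\mu(U)/2\le4.5|Q| .
\]
The threshold for $\bx$ ranges over an interval of length $\kappa/(4\rho)$. Averaging over it gives the capacity bound for some $\xi$.

The bounds on the measure hold for every $\xi$. Outside $Y$ we have $\Delta(v)=\rho a(v)$, so $a(Y)\ge3|Q|/4$. Inside $Y$ we have $\gamma(v)=\rho d(v)$. Net outflows sum to zero, so Lemma~\ref{lem:output} gives
\[
\rho\,d(Y)\le\gamma(C)=\Delta(C)-\bz(C)\le\rho|Q|/4+\rho\big(d(C)+2|Q|\big)/100 .
\]
As $d(C)\ge0.9|Q|$, we get $d(C\setminus Y)\ge0.99\,d(C)-0.27|Q|\ge|Q|/2$.
\end{proof}

We find $Y$ by sorting $U$, promote the edges of $E_C$ leaving $Y$ to level $j$, and return nothing. We call the request \emph{cut}. By~\eqref{eq:heavy}, the promotions add at most $72|Q|/\kappa$ to $\tilde\mu(V)$.

\paragraph{Case 2: $\Delta(C)\ge\rho|Q|/4$.}
Here we extract paths from the flow of Lemma~\ref{lem:output}, treating each shortcut as a single edge. Give each $v\in C$ the sink capacity $\nabla(v)=\rho d(v)+\rho\mu(v)/100$. A shortcut may end outside $C$, at the location of a node whose vertex has left the cluster. For $v\notin C$, put $\nabla(v)=\infty$ and $\Delta(v)=0$. The net outflow at every vertex is then at least $\Delta(v)-\nabla(v)$. We proceed as follows.
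\begin{enumerate}
\item \emph{Truncate.} Make the flow acyclic (Fact~\ref{fact:round}) and visit the vertices in topological order. A vertex $v$ takes its source $\Delta(v)$ and the flow that still reaches it, absorbs as much as $\nabla(v)$ allows, and forwards the rest. By the bound on net outflow, the rest fits within the original flow on its outgoing arcs. Call $v$ \emph{full} if it absorbs $\nabla(v)$. Only full vertices forward flow. Since $\Delta(C)\le\rho|Q|$, the full vertices have total measure at most $100|Q|$.

\item \emph{Round.} Let $d'(v)=\mu(v)-a(v)\ge d(v)$ be the current number of tokens at $v$ outside $Q$. Reduce the amount absorbed at each $v\in C$ to at most $\rho d'(v)$, canceling flow in reverse topological order. As $\nabla(v)\le1.01\rho d'(v)+\rho a(v)/100$, the remaining value is at least $(1/4-1/100)\rho|Q|/1.01\ge\rho|Q|/5$. Attach a common source and a common sink, and round the flow to multiples of $\rho$ (Fact~\ref{fact:round}).

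\item \emph{Decompose.} The result consists of between $|Q|/5$ and $|Q|$ paths of value $\rho$. At most $a(v)$ start at $v$, and at most $d'(v)$ end at $v\in C$. We find their ends without listing them. In topological order, each vertex concatenates the lists of paths that reach it or start at it, and splits the result among its outgoing arcs and its sink. With balanced search trees, this takes $\Ot(1)$ time per arc and per path.

\item \emph{Inflate.} For each full vertex $v$, add $\mu(v)/\kappa$ to $\tilde\mu(v)$. This adds at most $100|Q|/\kappa$ in total.
\end{enumerate}
If at least $|Q|/10$ paths end in $C$, we assign their ends to distinct tokens and return them as class-$j$ shortcuts. We call the request \emph{matched}. Otherwise at least $|Q|/10$ paths end outside $C$. We then call the request \emph{escaped} and return nothing.

This satisfies Oracle~\ref{ora:matching}, because the call to \Solve{} repairs only towers of classes less than $j$. The work after \Solve{} returns is at most $\Ot(1)$ times the bound of Lemma~\ref{lem:time}.

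\subsection{Bounding the Congestion and the Measure}

Each inflation multiplies $\tilde\mu(v)$ by at least $1+1/(2\kappa)$. Since $1\le\tilde\mu(v)\le5m$, a vertex is full in at most $\kappa L$ requests. The rounded flow of a request uses an edge or shortcut only if one of its ends is full, so at most $2\kappa L$ requests use it. In one request of level $j$, an edge carries at most $\kappa c_e+\rho_j\le2\kappa c_e$, by~\eqref{eq:heavy}. A shortcut of class $i<j$ carries at most $\rho_i/k$, even after rounding, because $\rho_i/k$ is a multiple of $\rho_j$. We have shown the following.

\begin{claim}\label{cl:usage}
Summed over all matched and escaped requests, the rounded flows place at most $4\kappa^2Lc_e$ on each edge $e$, and at most $2\kappa L\rho_i/k$ on each shortcut of class $i$.
\end{claim}

\begin{lemma}\label{lem:congestion}
The set of all shortcuts ever created has congestion $\Gamma\le L^{24}$.
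\end{lemma}
\begin{proof}
Let $\Gamma_i$ be the congestion of all edges ever added at height $i$, over all towers of all classes. By Claim~\ref{cl:usage},
\[
\Gamma_0\le4\kappa^2L+(2\kappa L/k)\,\Gamma .
\]
An edge of height $i-1$ is used in at most one edge of height $i$, since it is deleted when used. A link is used in at most $D$ edges, since these are all incident to its parent. By Claim~\ref{cl:links}, we get $\Gamma_i\le\Gamma_0+2DL^{17}$ for all $i$. Summing over the heights and adding the links,
\[
\Gamma\le L\big(\Gamma_0+2L^{22}\big)\le4L^{16}+2L^{23}+\Gamma/2 .
\]
At any moment $\Gamma$ is finite, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:requests}
The sum of $|Q|$ over all completed requests is at most $9L^6\mu(V)$.
\end{lemma}
\begin{proof}
A vertex belongs to at most $J(1+\log n)\le L^2$ towers during the run. So the numbers $N$ of Lemma~\ref{lem:tower} sum to at most $L^2\mu(V)$ over all towers. We bound each kind of request separately.

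\emph{Matched} requests contribute at most $8L^6\mu(V)$, by Lemma~\ref{lem:tower}.

After a \emph{cut} request, no cluster of $\calP_j$ meets both $Y$ and $C\setminus Y$. So all vertices of one of these sets have moved, bringing at least $|Q|/2$ tokens to new towers. These requests contribute at most $2L^2\mu(V)$.

\emph{Stale} requests of one level occupy disjoint time intervals, and $\mu(V)$ grows by more than $|Q|$ during each. They contribute at most $L\mu(V)$ over all levels.

In an \emph{escaped} request of level $j$, a path leaves $C$ along a shortcut whose ends lie in different clusters of $\calP_j$. The unrolled walk of that shortcut contains an edge of $F_j$, and $F_j$ only grows. So the values $\rho_i$ of all such shortcuts sum to at most $\Gamma\,\bc(F_j)\le\Gamma\rho_j\mu(V)$, by~\eqref{eq:weights}. Each path has value $\rho_j$. By Claim~\ref{cl:usage}, the number of escaping paths of level $j$ is at most $(2\kappa L\Gamma/k)\mu(V)\le\mu(V)$. These requests contribute at most $10L\mu(V)$ over all levels.
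\end{proof}

We can now remove the assumption made in Section~\ref{sec:hierarchy}.

\begin{lemma}\label{lem:measure}
Throughout the run, $\tilde\mu(V)\le4m$.
\end{lemma}
\begin{proof}
Initially $\tilde\mu(V)=2m$. The counters change only at the completion of a request $Q$, and then by at most $100|Q|/\kappa$ in total. Suppose the bound holds just before such a completion. Then $|Q|\le4m$, so $\tilde\mu(V)\le5m$ just after it, and all of the lemmas above apply up to that moment. By Lemma~\ref{lem:requests},
\[
\tilde\mu(V)\le2m+900L^6\mu(V)/\kappa\le2m+\tilde\mu(V)/2 .\qedhere
\]
\end{proof}

\section{The Approximate Max Flow Algorithm}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $G=(V,E,\bc)$ be an undirected graph with integer capacities in $[1,W]$, let $\bb$ be a demand, and let $0<\eps\le1$. There is a deterministic algorithm that runs in $O((m+n)\eps^{-2}\log^{O(1)}(2mW/\eps))$ time and returns either
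\begin{enumerate}
\item a set $S\subseteq V$ with $\bb(S)>\delta S$, or
\item a flow that routes $\bb$ with congestion at most $1+\eps$.
\end{enumerate}
\end{theorem}
\begin{proof}
If a connected component has positive total demand, return it. Otherwise we treat the components separately, so assume that $G$ is connected. Build the initial hierarchy and its towers, and run \Solve{} on the main problem. Stop early if the total volume of its own steps exceeds $4\kappa m/\theta^2$.

\emph{If we stop early,} then $\calE(\bx)<-m$ by Lemma~\ref{lem:output}. By~\eqref{eq:weights} and Lemma~\ref{lem:measure}, we have $\sum_e\omega_e\le2m$. Since $\varphi(\xi)\ge|\xi|-1/2$,
\[
-m>\calE(\bx)\ge\sum_{e=vw}c_e|x_v-x_w|-m-\langle\bb,\bx\rangle .
\]
With $S_\xi=\{v:x_v>\xi\}$, this says that $\int_{-\infty}^\infty(\bb(S_\xi)-\delta S_\xi)\,d\xi>0$. We find a set $S_\xi$ as in (1) by sorting.

\emph{If \Solve{} returns,} we unroll the flow of Lemma~\ref{lem:output}. Its part on $E$ has congestion at most $1$. By Lemma~\ref{lem:congestion}, its part on the shortcuts adds at most $\eps\Gamma/k\le\eps/2$. The flow routes $\bb-\bz$, where $\|\bz\|_1\le4\tau_J\mu(V)\le16\theta\le\eps/2$. We route $\bz$ along any spanning tree. Capacities are at least $1$, so this adds at most $\eps/2$ to the congestion.

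\emph{Running time.} Maintaining the partitions and the towers takes $\Ot(m)$ time, by Fact~\ref{fact:conn} and Lemma~\ref{lem:tower}. The completed requests have total size $\Ot(m)$ by Lemma~\ref{lem:requests}, and at most $J$ requests are open at any time. With Lemma~\ref{lem:tower}, it follows that all events together have size $\Ot(m)$. A call to \Route{} that returns a cut, together with the repair that follows, takes $\Ot(1)$ time per unit of size of its event, apart from the oracle (Lemma~\ref{lem:route} and Claim~\ref{cl:descent}). So these take $\Ot(m)$ time in total.

The remaining work is covered by Lemma~\ref{lem:time}. The values $M_0$ sum to $\Ot(m)$. The volumes $M$ sum to $\Ot(m/\theta^2)$, by~\eqref{eq:request} and the stopping rule. The values $\Lambda$ sum to $\Ot(m)$, because at most $J+1$ calls are open at once. These bounds hold at every moment of the run, so the run ends within $\Ot(m/\theta^2)=\Ot(m/\eps^2)$ time.

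Finally, we unroll the shortcuts from newest to oldest. Edges of positive height have explicit walks of total length $\Ot(m)$. The shortcuts returned by one request are unrolled together. We repeat the decomposition step of that request, now storing each path's flow value in the search trees along with subtree sums, and read off the total on each arc. The links of a tower are unrolled together by prefix sums along its line. All of this fits within the time already spent.
\end{proof}

A binary search over the scale of $\bb$ now finds a routing within a factor $1+\eps$ of the optimal congestion. For a single source and sink, the dependence on $W$ disappears by a standard rounding.

\begin{corollary}\label{cor:maxflow}
In a connected undirected graph with arbitrary positive capacities, a $(1-\eps)$-approximate maximum $(s,t)$-flow and a $(1+\eps)$-approximate minimum $(s,t)$-cut can be computed deterministically with $O(m\eps^{-2}\log^{O(1)}(m/\eps))$ arithmetic operations.
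\end{corollary}
\begin{proof}
Assume $\eps\le1/4$. Let $c^*$ be the largest bottleneck capacity of an $(s,t)$-path, which we read from a maximum spanning tree. The max flow value $\nu$ lies in $[c^*,mc^*]$. Cap all capacities at $3mc^*$ and round them down to multiples of $\eps c^*/m$. After rescaling, they are integers at most $3m^2/\eps$.

Binary search with Theorem~\ref{thm:main} gives a value $\nu'$, a flow of value $\nu'$ and congestion $1+\eps$, and an $(s,t)$-cut of rounded capacity less than $\nu'+\eps c^*/m$. Since $\nu'\le(1+\eps)\nu$, this cut contains no capped edge. Its true capacity is therefore at most $\nu'+2\eps\nu$, which also shows that $\nu'\ge(1-2\eps)\nu$. Divide the flow by $1+\eps$, and rescale $\eps$ by a constant.
\end{proof}

\appendix

\section{Deterministic Fair Cuts}\label{sec:fair}

The following reduction is that of Li and Li~\cite{LL25}; see also Appendix A of~\cite{FLL25}. We restate it so that it needs only Theorem~\ref{thm:main}.

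\begin{theorem}\label{thm:fair}
Let $G$ be connected with integer capacities in $[1,W]$, and let $s\ne t$ be vertices. In deterministic $\Ot(m/\eps^2)$ time, we can find an $(s,t)$-cut $S$ and a feasible $(s,t)$-flow that sends at least $(1-\eps)c_e$ out of $S$ along every edge $e$ leaving $S$.
\end{theorem}
\begin{proof}
Let $\eps'=\eps/(4L)$. We maintain an $(s,t)$-cut $S$ and an $(s,t)$-flow $f+f'$, where $f$ has congestion at most $1$ and, after $r$ rounds, $f'$ has congestion at most $r\eps'$. Initially $S=\{s\}$ and $f=f'=0$. Orient the edges of the cut away from $S$, and call such an edge \emph{saturated} if $f_e\ge(1-\eps/4)c_e$. Let $\Psi$ be the sum of $c_e-f_e$ over the unsaturated edges of the cut.

In one round, let $G'$ be $G$ without the saturated edges. Let $\mathbf d$ be the demand routed by the restriction of $f$ to $G'$. The function $\operatorname{res}(X)=\delta_{G'}X-\mathbf d(X)$ is nonnegative and submodular, and $\operatorname{res}(S)=\Psi$. Apply Theorem~\ref{thm:main} to $G'$ with accuracy $\eps'$ and demand $\mathbf d+(\Psi/2)(\mathbf 1_s-\mathbf 1_t)$.

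If it returns a set $X$, then $X$ is an $(s,t)$-cut with $\operatorname{res}(X)<\Psi/2$. By submodularity, one of $X\cap S$ and $X\cup S$ has $\operatorname{res}\le3\Psi/4$, and we make it the new $S$. A removed edge can cross this cut only in its saturated direction, so the new value of $\Psi$ is at most $3\Psi/4$.

If it returns a flow, we clip that flow to the capacities and use it in place of $f$ on $G'$. The clipped-off part is added to $f'$. The unsaturated edges of the cut had total capacity at most $4\Psi/\eps$, so the new value of $\Psi$ is at most $\Psi/2+4\eps'\Psi/\eps\le3\Psi/4$.

Within $L$ rounds we have $\Psi<\eps/4$, so every edge of the cut is saturated. We return $S$ and $(f+f')/(1+\eps/4)$.
\end{proof}

\section{Omitted Proofs}\label{sec:omitted}

\subsection{Proof of Lemma~\ref{lem:local}}

Add a vertex for each group, joined to its nodes by arcs of infinite capacity. Add a common source and a common sink, joined to the group vertices by arcs whose capacities are the budgets. Run Dinic's algorithm, augmenting one unit at a time, until no augmenting path has at most $h+4$ arcs. This takes at most $h+4$ phases.

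A shortest augmenting path ends as soon as it reaches a sink group with unspent budget. So a phase needs to scan only the source groups, the nodes in no sink group, and the at most $t$ exhausted sink groups. It takes $O(D(n_0+Kt)+ht)$ steps. Each augmentation uses at most $h$ edges of $H$. So the final flow, of value $p$, decomposes into $p$ paths of total length at most $ph$, after discarding cycles.

Suppose $A^+$ and $A^-$ are nonempty. Let $U_r$ be the set of nodes reachable from $A^+$ by at most $r$ residual arcs of $H$. Then $U_h$ is disjoint from $A^-$. Put $\zeta=\eta/(2D)=1/(2L^7)$. If
\[
|U_{r+1}\setminus U_r|>\zeta\min(|U_r|,|\overline{U_r}|)\qquad\text{for all }r<h,
\]
then the ratio $|U_r|/|\overline{U_r}|$ grows by a factor of at least $(1+\zeta)^h\ge2^{L/2}>|H|^2$, which is impossible. Let $U=U_r$ for an $r<h$ where the inequality fails.

Let $q$ be the number of edges leaving $U$ that have residual capacity outward. They all end in $U_{r+1}\setminus U_r$, so $q\le(\eta/2)\min(|U|,|\overline U|)$. Every other edge leaving $U$ carries $\sigma$ outward. The net flow out of $U$ along edges of $H$ is at most $p$, so $\sigma(\delta_H(U)-q)-\sigma q\le p$. Hence $\delta_H(U)\le p/\sigma+2q$. \qed

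\subsection{Bookkeeping for Lemma~\ref{lem:time}}

The vertices of each cluster are kept in a balanced search tree that supports rank queries and stores their total measure. All promotions, moves, and increases of $\mu$ are appended to a global log.

A call to \Solve{} stores only the nonzero entries of its vectors, in balanced search trees, so it never initializes data for all of $C$. It also stores the nonzero sums of $\ex$, $\br_i$, and $\by_i$ over clusters, and lists of the clusters that are violated or have unpaired charges. A step on $X$ scans $X$ and its incident edges, of which there are at most $\mu(X)$. It updates at most $L$ cluster sums for each affected vertex. When the call resumes after a repair, it reads the new part of the log and updates its data at the affected vertices and edges. This takes $\Ot(1)$ time per unit of churn.

To find a vertex of a cluster at which $\by_i$ has room in a given direction, the call keeps a second search tree holding the vertices without room. A binary search that compares ranks in the two trees finds a vertex of the first that is missing from the second, in $O(\log^2n)$ time.

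\end{document}
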